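\documentclass[10pt]{article}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\e{\varepsilon}

\begin{document}
\title{A Liouville theorem for minimal solutions of periodic variational problems in the plane}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study entire minimizers of $\int F(x,u,Du)\,dx$ on $\R^2$, where $F$ is uniformly convex in the gradient and periodic in both $x$ and $u$. We prove that every minimizer of at most linear growth stays at bounded distance from a linear function, with a bound of the form that Moser obtained for minimizers without self-intersections. In the plane, this extends the Liouville theorem of Moser and Struwe to integrands that depend on $u$. It also shows that area-minimizing entire Lipschitz graphs in a periodic metric on $\R^3$ are plane-like. The homogenized integrand is in general neither differentiable nor known to be uniformly convex, so the usual improvement of flatness is not available. In its place we count the saddles of the tilted graphs of the solution.
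\end{abstract}

\section{Introduction}

Let $F(x,u,p)$ be $\Z^3$-periodic in $(x,u)\in\R^2\times\R$ and uniformly convex in $p$ (the exact hypotheses are listed in Section 1.1), and put
$$
E(u;\Omega):=\int_\Omega F(x,u,Du)\,dx .
$$
Let $u\in H^1_{loc}(\R^2)$ be a {\it minimal solution}, that is,
$$
E(u;\Omega)\leq E(u+\varphi;\Omega)\quad\hbox{for all bounded open }\Omega\subset\R^2\hbox{ and all }\varphi\in H^1_0(\Omega).
\leqno(P)
$$
The model case is $F=\frac12|p|^2+V(x,u)$ with $V$ periodic, for which $u$ solves $\Delta u=V_u(x,u)$. A geometric example is a graph of bounded slope that minimizes area for a periodic Riemannian metric on $\R^3$.

\medskip

Moser's theory of $(P)$ \cite{Mo} rests on one further hypothesis: $u$ has {\it no self-intersections}, meaning that the translates $u(\cdot+k)+m$, $(k,m)\in\Z^2\times\Z$, are totally ordered. From it he deduces that $u$ is {\it plane-like}, i.e.\ that $u-\alpha\cdot x$ is bounded for some {\it rotation vector} $\alpha$. For functions of one variable the hypothesis follows from minimality \cite{ALD}, \cite{Ba1}. In the plane it does not, as harmonic polynomials show. The Liouville problem for $(P)$ asks whether linear growth alone forces a minimal solution to be plane-like. We show that it does.

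\begin{theorem}\label{thm:main}
Assume (F1)--(F3) of Section 1.1. Let $u$ be a minimal solution on $\R^2$ with $u(x)\leq M(1+|x|)$ for some $M>0$. Then there is $\alpha\in\R^2$ such that
\begin{equation}\label{planelike}
|u(x)-u(y)-\alpha\cdot(x-y)|\leq C(1+|\alpha|)\quad\hbox{ for all }x,y\in\R^2,
\end{equation}
where $C$ depends only on $F$.
\end{theorem}

We assume no smallness or nondegeneracy of the medium and no monotonicity of $u$. To our knowledge the statement was open even for the model case and for solutions with bounded gradient.

\medskip

\noindent{\bf Literature}

\medskip

When $F$ does not depend on $u$, solutions of linear growth are sums of a linear and a periodic function, in every dimension. This is due to Avellaneda and Lin \cite{AL} for linear equations and to Moser and Struwe \cite{MS} for nonlinear ones. In that case $u(\cdot+k)-u$ solves a uniformly elliptic equation with no lower order terms. This structure is lost when $F$ depends on $u$.

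For general $F$, Moser \cite{Mo} constructed plane-like minimal solutions with every rotation vector, and Bangert \cite{Ba2} classified those without self-intersections. Caffarelli and de la Llave \cite{CL} constructed plane-like minimal surfaces in periodic media. The closest results on solutions that may intersect their translates are in \cite[Section 8]{Ba2}; see also \cite{JV}. There it is shown that a minimal solution with bounded gradient has a {\it limit of translates} without self-intersections, and that a plane-like minimal solution has no self-intersections if $(\alpha,1)$ is rationally independent. Wang and Wei \cite{WW} proved one-dimensional symmetry for $\Delta u=V'(u)$ when $u-\alpha\cdot x$ is bounded and $\alpha\neq0$. In the last two results the plane-like property is a hypothesis.

The idea of cutting a graph with tilted planes and following the resulting components goes back to the work of Bernstein \cite{Be} and Hopf \cite{H} on saddle surfaces. Savin \cite{Sa} and De Silva and Savin \cite{DS} used planar arguments of this kind for degenerate equations. The energy comparison in Section 3 is of the type used in \cite{Ba2} and \cite{J}.

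\medskip

\noindent{\bf The homogenized problem}

\medskip

Limits of the rescaled functions
$$
u_R(x):=u(Rx)/R,\qquad R\to\infty,
$$
minimize $\int A(Dv)$, where $A$ is the minimal average action. Senn proved that $A$ is strictly convex \cite{S1}. He also showed that gaps in the family of plane-like solutions produce corners of $A$ at rationally dependent slopes \cite{S2}. Thus the limit problem cannot be treated as uniformly elliptic, and two difficulties arise. One must show that the limits are linear using only strict convexity. One must then pass from $u-\alpha\cdot x=o(R)$ along a sequence of scales to a bound of order one, with no rate to iterate.

We handle both by looking at all the tilted functions
$$
u^q(x):=u(x)-q\cdot x,\qquad q\in\R^2,
$$
at once. Comparison with the plane-like solution of slope $q$ gives $u^q$ a maximum principle in strips, with an error that does not grow with the scale. We show that a sufficiently high bump of $u$ on a segment then forces a saddle of $u^q$ for an open set of $q$. On the other hand Crofton's formula on large circles bounds the average number of saddles.

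\medskip

\noindent{\bf A discussion on the scope of the result}

\medskip

The counting argument uses the topology of the plane, and we make no claim in higher dimensions. We also do not address Bangert's question \cite{Ba2} whether a plane-like minimal solution with rationally dependent $(\alpha,1)$ can have self-intersections.

\subsection{Assumptions and main results}

As in \cite{Mo}, we take $F\in C^{2,\gamma}(\R^2\times\R\times\R^2)$ for some $\gamma>0$, and assume for some $\Lambda\geq1$:
\begin{itemize}
\item[(F1)] (Periodicity) $F(x+k,u+m,p)=F(x,u,p)$ for $(k,m)\in\Z^2\times\Z$.
\item[(F2)] (Uniform convexity) $\Lambda^{-1}I\leq F_{pp}\leq\Lambda I$.
\item[(F3)] (Growth) $|F_{pu}|+|F_{px}|\leq\Lambda(1+|p|)$ and $|F_{uu}|+|F_{ux}|+|F_{xx}|\leq\Lambda(1+|p|^2)$.
\end{itemize}
After adding a constant to $F$ we have, for some $0<c_1<C_1$,
\begin{equation}\label{growth}
c_1|p|^2\leq F(x,u,p)\leq C_1(1+|p|^2).
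\end{equation}

Theorem~\ref{thm:main} is a consequence of the following result, which is proved in Section 5.

\begin{theorem}\label{thm:tech}
Let $u$ be a minimal solution with $|u(x)-u(0)|\leq M(1+|x|)$, where $M\geq1$. Suppose that $u_{R_j}\to v$ locally uniformly for a sequence $R_j\to\infty$. Then:
\begin{itemize}
\item[(a)] $v(x)=\alpha\cdot x$ for some $\alpha\in\R^2$.
\item[(b)] $|u(x)-u(0)-\alpha\cdot x|\leq CM$ in $\R^2$. The constant $C$ depends only on $F$, and can be taken the same for all translates of $F$.
\end{itemize}
\end{theorem}

\begin{corollary}\label{cor}
\begin{itemize}
\item[(a)] If in Theorem~\ref{thm:main} the numbers $\alpha_1,\alpha_2,1$ are rationally independent, then $u$ has no self-intersections.
\item[(b)] Let $g$ be a smooth $\Z^3$-periodic Riemannian metric on $\R^3$. Let $u:\R^2\to\R$ be Lipschitz, and suppose that its graph minimizes $g$-area under compactly supported variations of $u$. Then the graph lies between two parallel planes.
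\end{itemize}
\end{corollary}

\noindent{\bf Proof of Theorem~\ref{thm:main}}

\medskip

By the Harnack estimate \eqref{harnack} below, the one-sided growth bound implies a two-sided one. By Theorem~\ref{thm:reg}, $u_R$ then converges locally uniformly along some sequence $R_j\to\infty$. Hence Theorem~\ref{thm:tech} gives $\alpha$ such that $u^\alpha$ is bounded.

Choose $y$ with $u^\alpha(y)>\sup u^\alpha-1$. Then $u(y+x)-u(y)\leq1+|\alpha||x|$, and \eqref{harnack} yields
$$
|u(y+x)-u(y)|\leq C(1+|\alpha|)(1+|x|).
$$
Apply Theorem~\ref{thm:tech} to $u(y+\cdot)$, which is minimal for a translate of $F$ and whose rescalings converge to $\alpha\cdot x$. This gives \eqref{planelike}. \hfill$\Box$

\medskip

\noindent{\bf Proof of Corollary~\ref{cor}}

\medskip

Part (a) follows from \eqref{planelike} and the theorem of Bangert recalled above \cite[Theorem 8.4]{Ba2}.

For (b), the area integrand is $F_0(x,u,p)=\big(\det g\,\sum g^{ij}n_in_j\big)^{1/2}$ with $n=(-p,1)$. It satisfies (F1) and (F3), and its Hessian in $p$ is bounded and positive definite at each point. Let $\theta\geq0$ be smooth, convex and nondecreasing, with $\theta=0$ on $(-\infty,\|Du\|_\infty^2]$ and $\theta'=1$ near $+\infty$. Then $F:=F_0+\theta(|p|^2)$ satisfies (F1)--(F3). Since $F\geq F_0$ with equality along $u$, the function $u$ is minimal for $F$, and Theorem~\ref{thm:main} applies. \hfill$\Box$

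\section{Preliminaries}

A {\it local minimizer} of an integral functional in an open set $\Omega$ is a function in $H^1_{loc}(\Omega)$ that minimizes it under compactly supported $H^1$ variations. Note that $u_R$ is a local minimizer in $\R^2$ of
$$
E_R(f;\Omega):=\int_\Omega F(Rx,Rf,Df)\,dx .
$$
The proof of Theorem~\ref{thm:tech} relies on three known results.

\begin{theorem}[\cite{Mo}]\label{thm:moser}
\begin{itemize}
\item[(a)] Local minimizers of $E$ are of class $C^2$. If $w_1\leq w_2$ are local minimizers in a connected open set, then $w_1<w_2$ or $w_1\equiv w_2$.
\item[(b)] There is $c_0=c_0(F)$ such that for each $q\in\R^2$ there is a minimal solution $W_q$ with bounded gradient and
$$
|W_q(x)-W_q(0)-q\cdot x|\leq c_0(1+|q|)\quad\hbox{ in }\R^2 .
$$
\end{itemize}
\end{theorem}

The next statement combines the Harnack inequality, applied to $\sup_{B_2}f-f$, with the H\"older and Caccioppoli estimates.

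\begin{theorem}[\cite{GG}, \cite{DT}; see {\cite[Chapters 6 and 7]{Gi}}]\label{thm:reg}
Let $f$ be a local minimizer in $B_2$ of a functional whose integrand is continuous and satisfies \eqref{growth}. Then
$$
\|f-f(0)\|_{C^{0,\beta}(B_1)}+\|Df\|_{L^2(B_1)}\leq C\Big(\sup_{B_2}f-f(0)+1\Big),
$$
where $\beta>0$ and $C$ depend only on $c_1$ and $C_1$.
\end{theorem}

After rescaling, it follows that a minimal solution satisfies
\begin{equation}\label{harnack}
\sup_{B_R(y)}|u-u(y)|+\|Du\|_{L^2(B_R(y))}\leq C\Big(\sup_{B_{2R}(y)}u-u(y)+R\Big).
\end{equation}

\begin{theorem}\label{thm:hom}
\begin{itemize}
\item[(a)] {\rm(\cite{E}, \cite[Chapter 15]{BD})} There is a convex function $A$, obeying the bounds \eqref{growth}, such that on each bounded Lipschitz domain $\Omega$ the functionals $E_R(\cdot\,;\Omega)$ $\Gamma$-converge in $L^2(\Omega)$, as $R\to\infty$, to
$$
\bar E(f;\Omega):=\int_\Omega A(Df)\,dx .
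$$
\item[(b)] {\rm(\cite{S1})} The minimal average action $q\mapsto\lim_{R\to\infty}|B_R|^{-1}E(W_q;B_R)$ is strictly convex.
\end{itemize}
\end{theorem}

We also recall a standard compactness property.

\begin{lemma}\label{lem:compact}
Let either $\mathcal F_j=\mathcal F=E$, or $\mathcal F_j=E_{R_j}$ with $R_j\to\infty$ and $\mathcal F=\bar E$. Let $\Omega$ be a disc or a rectangle, let $f_j\rightharpoonup f$ in $H^1(\Omega)$, and suppose that
$$
\mathcal F_j(f_j;\Omega)\leq\mathcal F_j(f_j+\varphi;\Omega)+\delta_j\quad\hbox{for all }\varphi\in H^1_0(\Omega),\qquad\delta_j\to0 .
$$
Then $f$ is a local minimizer of $\mathcal F$ in $\Omega$, and $\mathcal F_j(f_j;B)\to\mathcal F(f;B)$ for each disc $B\Subset\Omega$.
\end{lemma}

\begin{proof}
Let $\Omega'\Subset\Omega''\Subset\Omega$ be discs or rectangles, and let $g\in H^1(\Omega)$ equal $f$ outside $\Omega'$. Take $g_j\to g$ in $L^2(\Omega'')$ with $\mathcal F_j(g_j;\Omega'')\to\mathcal F(g;\Omega'')$. Following De Giorgi, divide $\Omega''\setminus\Omega'$ into $N$ layers, and join $g_j$ to $f_j$ by a cutoff in the layer where $\int(1+|Df_j|^2+|Dg_j|^2)$ is smallest. Using this competitor and \eqref{growth} we get
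$$
\mathcal F_j(f_j;\Omega')\leq\mathcal F_j(g_j;\Omega'')+C/N+CN^2\|f_j-g_j\|^2_{L^2(\Omega''\setminus\Omega')}+\delta_j .
$$
Let $j\to\infty$, then $N\to\infty$, and then shrink $\Omega''$ to $\Omega'$. Together with lower semicontinuity this gives
$$
\mathcal F(f;\Omega')\leq\liminf\mathcal F_j(f_j;\Omega')\leq\limsup\mathcal F_j(f_j;\Omega')\leq\mathcal F(g;\Omega').
$$
Both claims follow, the second by taking $g=f$.
\end{proof}

The lemma, applied to the rescalings of $W_q$, identifies $A$ with the minimal average action. Thus $A$ is strictly convex. For each $q$ fix $z_q\in\partial A(q)$ and put
$$
A_q(\xi):=A(q+\xi)-A(q)-z_q\cdot\xi .
$$
This function is convex, vanishes at $0$ and is positive elsewhere. Hence for each $\e>0$ there is $c_\e=c_\e(q)\in(0,1]$ with
\begin{equation}\label{strict}
A_q(\xi)\geq c_\e(|\xi|-\e)\quad\hbox{ for all }\xi\in\R^2 .
\end{equation}

\section{Localization Lemmas}

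By a {\it strip} we mean the region between two parallel lines, of any direction and width. In this section we show that minimal solutions and their homogenized limits have the following property. As before, $f^q(x)=f(x)-q\cdot x$.

\begin{definition}
Let $\kappa\geq0$. A continuous function $f:\R^2\to\R$ satisfies $(S_\kappa)$ if
$$
\inf_{\partial U}f^q-\kappa(1+|q|)\leq f^q\leq\sup_{\partial U}f^q+\kappa(1+|q|)\quad\hbox{ in }U
$$
whenever $q\in\R^2$ and $U$ is a nonempty open subset of a strip on which $f^q$ is bounded.
\end{definition}

Observe that $(S_\kappa)$ is preserved by translations and by $f\mapsto-f$.

\begin{lemma}\label{lem:strip}
Let $u$ and $w$ be minimal solutions, with $Dw$ bounded. Let $P$ be a union of components of $\{u>w\}$. If $P$ lies in a strip and $u-w$ is bounded on $P$, then $u-w\leq1$ on $P$.
\end{lemma}

\begin{proof}
Put $\psi:=(u-w)1_P$. This function is bounded and locally Lipschitz. In this proof $C$ may depend on $w$, on $\sup\psi$ and on the strip.

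\medskip

1. Suppose first that $P$ is bounded. On a large disc we have $E(u-\psi)+E(w+\psi)=E(u)+E(w)$ and $E(u-\psi)\geq E(u)$. So $w+\psi$ is a minimizer in this disc, and $\psi\equiv0$ by Theorem~\ref{thm:moser}(a). Thus $\{u>w\}$ has no bounded component. The same holds with $w+1$ in place of $w$.

\medskip

2. In general, choose orthonormal coordinates $(\xi_1,\xi_2)$ and $d>0$ such that $P\subset\{|\xi_2|<d\}$. For integers $i$ and $N\geq1$ let
$$
Q_i:=\{i<\xi_1<i+1,\ |\xi_2|<d+1\},\qquad T_N:=\{|\xi_1|<N,\ |\xi_2|<d+1\}.
$$
Let $0\leq\eta\leq1$ be a Lipschitz cutoff vanishing outside a bounded open set $\Omega$. Comparing $u$ with $u-\eta\psi$, which differs from it only on $P$, we obtain
\begin{equation}\label{sub}
E(w+\psi;\Omega)\leq E(w+(1-\eta)\psi;\Omega).
\end{equation}
For concentric discs of radii $1\leq r<r'\leq2$ this gives
$$
\int_{B_r}|D\psi|^2\leq C\int_{B_{r'}\setminus B_r}|D\psi|^2+C(r'-r)^{-2}.
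$$
By hole filling and the usual iteration,
\begin{equation}\label{H1}
\|\psi\|_{H^1(Q_i)}\leq C\quad\hbox{ for all }i.
\end{equation}
Now take for $\eta$ a cutoff $\eta_N$ that equals $\min(1,(N+1-|\xi_1|)_+)$ for $|\xi_2|\leq d+1$. Then \eqref{sub} and \eqref{H1} give
\begin{equation}\label{excess}
E(w+\psi;T_N)\leq E(w;T_N)+C\quad\hbox{ for all }N.
\end{equation}

3. Let $V_i$ minimize $E(\cdot\,;Q_i)$ with boundary values $w+\psi$, and let
$$
\delta_i:=E(w+\psi;Q_i)-E(V_i;Q_i)\geq0 .
$$
The function equal to $V_i$ on each $Q_i\subset T_N$, and to $w+\eta_N\psi$ elsewhere, is a compact variation of $w$. Hence
$$
E(w;T_N)\leq E(w+\psi;T_N)-\sum_{Q_i\subset T_N}\delta_i+C .
$$
By \eqref{excess} we conclude that $\sum_i\delta_i<\infty$.

\medskip

4. Let $k_i\in\Z^2$ be a lattice point nearest to the center of $Q_i$, and let $m_i$ be the integer part of $w(k_i)$. Along a subsequence $i\to+\infty$ the rectangles $Q_i-k_i$ converge to a rectangle $Q$, and
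$$
w(\cdot+k_i)-m_i\rightharpoonup w_\infty,\qquad\psi(\cdot+k_i)\rightharpoonup\psi_\infty\quad\hbox{ in }H^1_{loc}(\R^2).
$$
Since $\delta_i\to0$, Lemma~\ref{lem:compact} shows that $w_\infty$ and $w_\infty+\psi_\infty$ are local minimizers of $E$ in $Q$. They are ordered, and they agree near two sides of $Q$. By Theorem~\ref{thm:moser}(a), $\psi_\infty=0$ in $Q$. Hence, along the subsequence,
$$
\int_i^{i+1}\max_{\xi_2}\psi^2\,d\xi_1\leq2\|\psi\|_{L^2(Q_i)}\|D\psi\|_{L^2(Q_i)}\to0 .
$$
The same argument applies as $i\to-\infty$. So $\psi<1$ on cross sections of the strip that lie arbitrarily far away in both directions. The components of $\{\psi>1\}$ are therefore bounded components of $\{u>w+1\}$, and by part 1 there are none.
\end{proof}

\begin{corollary}\label{cor:S}
Every minimal solution $u$ satisfies $(S_\kappa)$ with $\kappa=2c_0+2$.
\end{corollary}

\begin{proof}
Given $q$ and $U$, let $\mu:=\sup_{\partial U}u^q$. Adding an integer to $W_q$ gives a minimal solution $w$ with
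$$
\mu<w^q\leq\mu+2c_0(1+|q|)+1 .
$$
Since $u<w$ on $\partial U$, Lemma~\ref{lem:strip} applies to $P=U\cap\{u>w\}$ and gives the upper bound. For the lower bound we use $-u$ and $-W_q$, which are minimal for $F(x,-u,-p)$.
\end{proof}

\begin{lemma}\label{lem:S0}
Every continuous local minimizer $v$ of $\bar E$ in $\R^2$ satisfies $(S_0)$.
\end{lemma}

\begin{proof}
Given $q$, $U$ and $\e>0$, let $w:=q\cdot x+\sup_{\partial U}v^q+\e$ and $\psi:=(v-w)_+1_U\in H^1_{loc}$. Part 2 of the proof of Lemma~\ref{lem:strip} used only minimality and \eqref{growth}, so \eqref{excess} holds for $\bar E$. As $\psi$ is bounded, so are the integrals $\int_{T_N}D\psi$. Hence $\int_{\R^2}A_q(D\psi)<\infty$, and \eqref{strict} yields
$$
\int_i^{i+1}\max_{\xi_2}\psi\,d\xi_1\leq\|D\psi\|_{L^1(Q_i)}\to0\quad\hbox{ as }|i|\to\infty .
$$
Thus $\psi<\e$ on cross sections arbitrarily far away in both directions. Let $\varphi$ equal $(\psi-\e)_+$ between two of them and $0$ elsewhere. Comparing $v$ with $v-\varphi$ gives $\int A_q(D\varphi)\leq0$, so $\varphi=0$. It follows that $v^q\leq\sup_{\partial U}v^q+2\e$ in $U$. The lower bound is symmetric.
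\end{proof}

\section{Saddles of Tilted Graphs}

Throughout this section $f$ is any function satisfying $(S_\kappa)$. We first show that for all but countably many $q$ one can climb from any point to arbitrarily large values of $f^q$, while descending only by a fixed amount. Let $P(y,q,h)$ denote the component of $\{f^q>f^q(y)-h\}$ that contains $y$.

\begin{lemma}\label{lem:climb}
There is a countable set $Z=Z(f)\subset\R^2$ with the following property. If $q\notin Z$, $y\in\R^2$ and $h>4\kappa(1+|q|)$, then $f^q$ is unbounded above on $P(y,q,h)$.
\end{lemma}

\begin{proof}
For $y\in\Q^2$ and rational $h>0$, let $Z(y,h)$ be the set of all $q$ such that
$$
h>4\kappa(1+|q|)\quad\hbox{ and }\quad f^q\leq f^q(y)+h/4\ \hbox{ on }P(y,q,3h/4).
$$
We claim that $Z(y,h)$ has at most one element. Suppose it contains $q_1\neq q_2$. Put $g_i:=f^{q_i}-f^{q_i}(y)$, and let $U$ be the component of $\{\min(g_1,g_2)>-3h/4\}$ containing $y$. Then
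$$
-3h/4\leq g_i\leq h/4\quad\hbox{ on }\overline U,\qquad i=1,2 .
$$
Since $g_1-g_2$ is a nonconstant affine function, $U$ lies in a strip. At each point of $\partial U$ one of the $g_i$ equals $-3h/4$. So for $q=(q_1+q_2)/2$ we have
$$
f^q-f^q(y)=(g_1+g_2)/2\leq-h/4\quad\hbox{ on }\partial U .
$$
Now $(S_\kappa)$, evaluated at $y$, gives $h/4\leq\kappa(1+|q|)$. This is impossible because $|q|\leq\max|q_i|$.

Let $Z$ be the union of the sets $Z(y,h)$. Suppose that $h>4\kappa(1+|q|)$ and that $f^q$ is bounded above on $P=P(y,q,h)$. Decreasing $h$, we may assume that it is rational. Choose $y'\in P\cap\Q^2$ with $f^q(y')>\sup_Pf^q-h/4$. Then $P(y',q,3h/4)\subset P$, and so $q\in Z(y',h)$.
\end{proof}

\begin{definition}\label{def:saddle}
Let $s<t$ and $h>0$. A continuous function $g$ has an {\rm $(s,t,h)$-saddle} if there are a segment $I$ and a polygonal path $\Gamma$, with no vertex on the line containing $I$, such that $\Gamma$ crosses $I$ an odd number of times and
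$$
\begin{array}{ll}
g<t\ \hbox{ on }I,&\quad g<s-h\ \hbox{ at both ends of }I,\\[2pt]
g>s\ \hbox{ on }\Gamma,&\quad g>t+h\ \hbox{ at both ends of }\Gamma .
\end{array}
$$
\end{definition}

A saddle persists under perturbations of $g$ that are small on $I\cup\Gamma$. The next lemma produces a saddle from a bump on a segment, by rotating a plane about that segment.

\begin{lemma}\label{lem:bump}
Let $e,\nu$ be an orthonormal basis, let $I\subset\R e$ be a segment, and let $y\in I$. Let $a\notin\{q\cdot e:q\in Z\}$ and $g:=f^{ae}$. Suppose that $s<t$, that $L,\sigma_0>0$, that $h>4\kappa(1+|a|+L)$, and that
\begin{itemize}
\item[(i)] $g<t$ on $I$, $\ g<s-h$ at both ends of $I$, and $g(y)>s+h$;
\item[(ii)] for both signs, $g(y\pm\sigma\nu)+L\sigma$ is larger than $s$ for $0\leq\sigma\leq\sigma_0$, and larger than $t+h$ for $\sigma=\sigma_0$.
\end{itemize}
Then $f^q$ has an $(s,t,h)$-saddle for some $q=ae+\lambda\nu$ with $|\lambda|\leq L$.
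\end{lemma}

\begin{proof}
The functions $g_\lambda:=f^{ae+\lambda\nu}$ all agree with $g$ on $I$. Fix $y_0=y+\e\nu$, with $0<\e<\sigma_0$ so small that $g_\lambda>s+h$ on the segment $[y,y_0]$ for all $|\lambda|\leq L$. Call a polygonal path {\it admissible for} $\lambda$ if it starts at $y_0$, has no vertex on $\R e$, stays in $\{g_\lambda>s\}$, and ends in $\{g_\lambda>t+h\}$.

Since $ae+\lambda\nu\notin Z$, Lemma~\ref{lem:climb} provides an admissible path for every $\lambda\in[-L,L]$. Let $J_0$ be the set of $\lambda$ that have an admissible path crossing $I$ an even number of times, and define $J_1$ likewise with an odd number. These sets are relatively open and cover $[-L,L]$. By (ii), the segment $[y_0,y+\sigma_0\nu]$ shows that $-L\in J_0$, and the segment $[y_0,y-\sigma_0\nu]$ shows that $L\in J_1$. By connectedness some $\lambda$ belongs to both. Joining its two paths at $y_0$ gives $\Gamma$.
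\end{proof}

We call a component of $\{f^q>t\}$ {\it ascending} if $f^q$ is unbounded above on it. Let $N_q(t)\leq\infty$ be the number of ascending components.

\begin{lemma}\label{lem:split}
Let $q\notin Z$ and $s<t$.
\begin{itemize}
\item[(a)] Each ascending component of $\{f^q>s\}$ contains an ascending component of $\{f^q>t\}$. Moreover $1\leq N_q(s)\leq N_q(t)$.
\item[(b)] If $f^q$ has an $(s,t,h)$-saddle with $h>4\kappa(1+|q|)$, then $N_q(t)\geq N_q(s)+1$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $h>4\kappa(1+|q|)$. By Lemma~\ref{lem:climb}, $f^q$ is unbounded above, and a component of $\{f^q>t\}$ is ascending as soon as $f^q>t+h$ at one of its points. This proves (a).

In (b), the two ends of $\Gamma$ lie in ascending components of $\{f^q>t\}$, and in the same component of $\{f^q>s\}$. By (a) it suffices to show that their components in $\{f^q>t\}$ are different. If not, we can close up $\Gamma$ by a polygonal path in $\{f^q>t\}$, which does not meet $I$. The resulting loop crosses $I$ an odd number of times, so it has different winding numbers about the two ends of $I$. Hence one of these ends lies in a bounded component $U$ of the complement of the loop. On $\partial U$ we have $f^q>s$, while $f^q<s-h$ at that end. This contradicts $(S_\kappa)$.
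\end{proof}

Finally we bound $N_q$ in terms of the behavior of $f$ at infinity. It is important that the bound depends neither on $t$ nor on the size of $f^\alpha-\tilde f$.

\begin{proposition}\label{prop:count}
Let $\alpha\in\R^2$ and $\delta>0$. Suppose that $\tilde f\in C^1(\R^2)$, that $f^\alpha-\tilde f$ is bounded, and that for a sequence $R_j\to\infty$
\begin{equation}\label{small}
\sup_{B_{R_j}}|\tilde f|\leq\delta R_j,\qquad\int_{B_{R_j}}|D\tilde f|\leq\delta R_j^2 .
\end{equation}
Let $t\in\R$, let $m\geq2$ be an integer, and suppose that $N_q(t)\geq m$ for all $q\in B_\rho(q_0)\setminus Z$. Then
\begin{equation}\label{count}
m\pi\rho^2\leq\pi(\rho+2\delta)^2+4\delta(|q_0-\alpha|+\rho).
\end{equation}
\end{proposition}

\begin{proof}
Let $K:=\sup|f^\alpha-\tilde f|$ and $e_\theta:=(\cos\theta,\sin\theta)$. Choose $r_j\in(R_j/2,R_j)$ with $\int_{\partial B_{r_j}}|D\tilde f|\leq2\delta R_j$, and put
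$$
\phi_j(\theta):=\frac{\tilde f(r_je_\theta)-t-K-1}{r_j}.
$$
Then $\limsup\|\phi_j\|_\infty\leq2\delta$ and $\int_0^{2\pi}|\phi_j'|\leq4\delta$.

Fix $q\in B_\rho(q_0)\setminus Z$ and $m$ ascending components of $\{f^q>t\}$. By Lemma~\ref{lem:split}(a), each of them contains an unbounded connected set on which $f^q>t+2K+1$. So for large $j$ the circle $\partial B_{r_j}$ contains $m$ points where $f^q>t+2K+1$, one in each component. On the arc between two consecutive ones there is a point where $f^q\leq t$. The function $\phi_j(\theta)-(q-\alpha)\cdot e_\theta$ is positive at the points of the first kind and negative at those of the second kind. Hence it has at least $2m$ zeros for all large $j$.

Now \eqref{count} follows from Fatou's lemma and Lemma~\ref{lem:crofton}, applied to the disc $B_\rho(q_0-\alpha)$.
\end{proof}

\section{Behavior at Infinity}

\subsection{Basic setting and sketch of the proof}

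Let $u$, $M$, $R_j$ and $v$ be as in Theorem~\ref{thm:tech}. By \eqref{harnack},
\begin{equation}\label{energy}
\int_{B_R}|Du|^2\leq CM^2R^2\quad\hbox{ for }R\geq1 .
\end{equation}
So $u_{R_j}\rightharpoonup v$ in $H^1_{loc}$. By Lemma~\ref{lem:compact}, $v$ is a continuous local minimizer of $\bar E$, and $v(0)=0$. By Section 3, $u$ satisfies $(S_\kappa)$ with $\kappa=2c_0+2$, and $v$ satisfies $(S_0)$.

If $v$ were not linear on some ray from the origin, then $u^q$ would have a new saddle at each of infinitely many scales, for all $q$ in a fixed disc. Proposition~\ref{prop:count} excludes this, so $v$ is a cone. Minimizing cones are linear by Lemma~\ref{lem:cone} (Step 1). Strict convexity then allows us to use Proposition~\ref{prop:count} with $\delta$ arbitrarily small (Step 2). This rules out saddles of $u^q$ above a fixed height at every scale (Step 3), and therefore also bumps of $u$ (Step 4).

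\subsection{Proof of Theorem~\ref{thm:tech}}

\noindent{\bf Step 1. The limit $v$ is linear}

\medskip

By Lemma~\ref{lem:cone} it suffices to show that $v$ is positively homogeneous of degree one. Suppose not. Since $v$ is continuous and $v(0)=0$, there are a unit vector $e$ and a segment $I=[r_1e,r_2e]$, $0<r_1<r_2$, on which $v$ is not affine. Replacing $(u,v)$ by $(-u,-v)$ if necessary, we may assume that $v$ lies above its chord at some point of $I$. Then, for all $a$ in an open interval,
$$
\mu(a):=\max_Iv^{ae}
$$
is larger than the values of $v^{ae}$ at the ends of $I$. Since $r_1>0$, the function $\mu(a)$ is strictly decreasing. So we can fix $a$ in this interval with $\mu:=\mu(a)\neq0$ and $a\notin\{q\cdot e:q\in Z(v)\}$.

Let $y\in I$ be a maximum point. Take $0<h<|\mu|/2$ so small that $v^{ae}<\mu-3h$ at the ends of $I$, and put $s:=\mu-2h$, $t:=\mu+h$. Note that
\begin{equation}\label{level}
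0\notin[s,t].
\end{equation}
Choose $\sigma_0$ so that $v^{ae}>s$ on $\overline{B_{\sigma_0}(y)}$, and then $L>4h/\sigma_0$. Lemma~\ref{lem:bump}, with $\kappa=0$, gives $q_0$ such that $v^{q_0}$ has an $(s,t,h)$-saddle.

By uniform convergence there are $\rho>0$ and $j_0$ such that $u^q$ has an $(R_js,R_jt,R_jh)$-saddle for all $q\in B_\rho(q_0)$ and $j\geq j_0$. We may also assume that $R_jh>4\kappa(1+|q_0|+\rho)$ for $j\geq j_0$. Given $m\geq2$, by \eqref{level} we can select $m$ indices $j\geq j_0$ for which the intervals $[R_js,R_jt]$ are disjoint. Let $t_m$ be the largest of their endpoints. Lemma~\ref{lem:split} then yields
$$
N_q(t_m)\geq m\quad\hbox{ for all }q\in B_\rho(q_0)\setminus Z(u),
$$
where $N_q$ refers to $u$. By \eqref{energy}, Proposition~\ref{prop:count} applies with $\alpha=0$, $\tilde f=u$ and $\delta=CM$. It bounds $m$ independently of $t_m$, a contradiction.

Thus $v(x)=\alpha\cdot x$ for some $\alpha$, which proves (a).

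\medskip

\noindent{\bf Step 2. Removing the small scale oscillation}

\begin{lemma}\label{lem:approx}
For each $\delta>0$ there is $\tilde u\in C^1(\R^2)$ such that $u^\alpha-\tilde u$ is bounded and $\tilde u$ satisfies \eqref{small} for all large $j$.
\end{lemma}

\begin{proof}
For $\ell\geq1$ define
$$
\bar u(x):=\frac1{|B_\ell|}\int_{B_\ell(x)}u,\qquad p(x):=D\bar u(x),\qquad H(x):=\frac{E(u;B_\ell(x))}{|B_\ell|}.
$$
Fix $\e>0$, and let $c_\e=c_\e(\alpha)$ be as in \eqref{strict}. We claim that if $\ell$ is large, then
\begin{equation}\label{coarse}
H(x)-A(\alpha)-z_\alpha\cdot(p(x)-\alpha)\geq c_\e\big(|p(x)-\alpha|-2\e\big)\quad\hbox{ for all }x\in\R^2 .
\end{equation}
Otherwise \eqref{coarse} fails at points $x_i$ for radii $\ell_i\to\infty$. Denote the corresponding values by $H_i$ and $p_i$. Since $c_1|p_i|^2\leq H_i$, the failure of \eqref{coarse} implies that $H_i$ is bounded. Let $k_i\in\Z^2$ be nearest to $x_i$, and let $m_i$ be the integer part of the mean of $u$ over $B_{\ell_i}(x_i)$. The functions
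$$
f_i(x):=\ell_i^{-1}\big(u(k_i+\ell_ix)-m_i\big)
$$
are bounded in $H^1$ on unit discs whose centers tend to $0$. Along a subsequence they converge weakly in $H^1_{loc}(B_1)$ to some $f\in H^1(B_1)$, and $p_i$ tends to the mean $\bar p$ of $Df$ over $B_1$. Theorem~\ref{thm:hom}(a) on smaller discs and Jensen's inequality give $\liminf H_i\geq A(\bar p)$. Hence $A_\alpha(\bar p-\alpha)\leq c_\e(|\bar p-\alpha|-2\e)$, which contradicts \eqref{strict}.

Fix $\ell$ as in the claim and average \eqref{coarse} over $B_{R_j}$. We have $\int_{B_{R_j}}H\leq E(u;B_{R_j+\ell})$. So by Lemma~\ref{lem:compact} the upper limit of the averages of $H$ is at most $A(\alpha)$. The averages of $p$ tend to $\alpha$, by the divergence theorem and part (a). Therefore
\begin{equation}\label{L1}
\limsup_{j\to\infty}R_j^{-2}\int_{B_{R_j}}|D\bar u-\alpha|\leq2\pi\e .
\end{equation}

The remainder $\omega:=u-\bar u$ need not be bounded, so we truncate it. By \eqref{energy}, for $R\geq\ell$,
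$$
\|D\omega\|_{L^2(B_R)}\leq CMR,\qquad\|\omega\|_{L^2(B_R)}\leq CM\ell R .
$$
Let $T\in C^1(\R)$ vanish on $[-K,K]$, with $0\leq T'\leq1$ and $T(\tau)-\tau$ bounded. Set
$$
\tilde u:=\bar u-\alpha\cdot x+T(\omega).
$$
Then $u^\alpha-\tilde u=\omega-T(\omega)$ is bounded. In particular $\sup_{B_{R_j}}|\tilde u|=o(R_j)$. Moreover
$$
\int_{B_R}|D(T(\omega))|\leq\frac1K\int_{B_R}|\omega||D\omega|\leq\frac{CM^2\ell}{K}R^2 .
$$
In view of \eqref{L1}, it remains to take $\e$ small and then $K$ large.
\end{proof}

\noindent{\bf Step 3. Absence of saddles}

\begin{lemma}\label{lem:nosaddle}
If $q_0\in\R^2$, $s<t$ and $h>4\kappa(1+|q_0|)$, then neither $u^{q_0}$ nor $(-u)^{q_0}$ has an $(s,t,h)$-saddle.
\end{lemma}

\begin{proof}
Suppose that $u^{q_0}$ has one. Then for all $q$ in a small disc $B_\rho(q_0)$ the function $u^q$ has one too, and $h>4\kappa(1+|q|)$. By Lemma~\ref{lem:split}, $N_q(t)\geq2$ for $q\in B_\rho(q_0)\setminus Z(u)$. By Lemma~\ref{lem:approx}, \eqref{count} holds with $m=2$ for every $\delta>0$. Letting $\delta\to0$ gives $2\pi\rho^2\leq\pi\rho^2$, a contradiction. For $-u$ we use $-\alpha$ and $-\tilde u$.
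\end{proof}

\noindent{\bf Step 4. The uniform bound}

\medskip

Put $L:=2M$ and $h:=4\kappa(1+5M)+M$. Fix an orthonormal basis $e,\nu$ and $r>0$. For $R_j\geq2$ consider the segment $I=[-R_je,re]$. The chord of $u$ over $I$ has slope $a_j$ with $|a_j|\leq2M$, and its value at the origin is
$$
b_j:=\frac{R_j\,u(re)+r\,u(-R_je)}{R_j+r}.
$$
This is also the value of $u^{a_je}$ at both ends of $I$.

Suppose that $u(0)>b_j+3h$. Choose $a\notin\{q\cdot e:q\in Z(u)\}$ so close to $a_j$ that $|a|\leq3M$ and $g:=u^{ae}$ is smaller than $u(0)-3h$ at the ends of $I$. Let $y:=0$, $s:=u(0)-2h$ and $t:=\max_Ig+1$. Then condition (i) of Lemma~\ref{lem:bump} holds. Condition (ii) holds for large $\sigma_0$, because
$$
g(\pm\sigma\nu)+L\sigma=u(\pm\sigma\nu)+2M\sigma\geq u(0)-M+M\sigma .
$$
So $u^q$ has an $(s,t,h)$-saddle for some $|q|\leq5M$, contrary to Lemma~\ref{lem:nosaddle}.

The same argument applies to $-u$, and thus $|u(0)-b_j|\leq3h$. By part (a), $b_j\to u(re)-r\alpha\cdot e$ as $j\to\infty$. Hence
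$$
|u(re)-u(0)-\alpha\cdot re|\leq3h\leq(72\kappa+3)M .
$$
Since $(S_\kappa)$ is translation invariant, the same $\kappa$ serves for all translates of $F$. This proves (b). \hfill$\Box$

\appendix

\section{Appendix}

Here we prove two facts that do not involve the periodic structure. The first is a form of Crofton's formula.

\begin{lemma}\label{lem:crofton}
For $\phi\in C^1(\R/2\pi\Z)$ let $n_\phi(q)$ be the number of $\theta\in[0,2\pi)$ with $\phi(\theta)=q\cdot e_\theta$. Then
$$
\int_{B_\rho(q_0)}n_\phi(q)\,dq\leq2\pi\big(\rho+\|\phi\|_\infty\big)^2+2(|q_0|+\rho)\int_0^{2\pi}|\phi'|\,d\theta .
$$
\end{lemma}

\begin{proof}
Let $e_\theta^\perp:=(-\sin\theta,\cos\theta)$. The map $\Phi(\theta,\sigma):=\phi(\theta)e_\theta+\sigma e_\theta^\perp$ on $[0,2\pi)\times\R$ takes the value $q$ exactly $n_\phi(q)$ times, and its Jacobian is $|\phi'(\theta)-\sigma|$. By the area formula, the left side is at most the integral of $|\phi'|+|\sigma|$ over $\Phi^{-1}(B_\rho(q_0))$. On this set $|\sigma|\leq|q_0|+\rho$, which bounds the integral of $|\phi'|$. Also $\sigma e_\theta^\perp\in B_{\rho+\|\phi\|_\infty}(q_0)$ there. By polar coordinates the integral of $|\sigma|$ is at most twice the area of this disc.
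\end{proof}

\begin{lemma}\label{lem:cone}
Let $A:\R^2\to\R$ be strictly convex and obey the bounds \eqref{growth}. If $v$ is a local minimizer of $\int A(Dv)$ in $\R^2$ and is positively homogeneous of degree one, then $v$ is linear.
\end{lemma}

\begin{proof}
In $\{x_1>0\}$ write $v=x_1g(s)$, where $s=x_2/x_1$ and $g\in H^1_{loc}(\R)$. Then
$$
Dv=p(s):=(g-sa,\,a),\qquad a:=g' .
$$
We show that $a$ is constant on each bounded open interval $J$. Then $v$ is linear in $\{x_1>0\}$. The hypotheses are invariant under rotations, so $v$ is linear in every half-plane through the origin, and the lemma follows.

\medskip

1. {\it First variation.} Convexity and \eqref{growth} give $|A(p)-A(p')|\leq C(1+|p|+|p'|)|p-p'|$. Let $A'(p;\cdot)$ be the one-sided directional derivative of $A$. For $\varphi,\xi\in C_c^\infty(\R^2)$, compare $v$ with the function $v_\e$ defined by
$$
v_\e\big(x_1,x_2+\e\xi(x)\big)=v(x)+\e\varphi(x).
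$$
Changing variables and letting $\e\downarrow0$, we obtain by dominated convergence
$$
\int\Big(A'(Dv;D\varphi-\partial_2v\,D\xi)+A(Dv)\,\partial_2\xi\Big)dx\geq0 .
$$
Let $\zeta,\eta\in C_c^\infty(J)$. Let $\chi$ be a smooth cutoff equal to $1$ on $[0,N]$ and supported in $[-1,N+1]$, with $|\chi'|\leq2$. Take
$$
\varphi=x_1^{-1}\chi(\log x_1)\zeta(s),\qquad\xi=x_1^{-1}\chi(\log x_1)\eta(s).
$$
We have $dx=x_1\,dx_1\,ds$ and $D(x_1^{-1}\zeta(s))=x_1^{-2}\mathcal D\zeta$, where $\mathcal D\zeta:=(-\zeta-s\zeta',\,\zeta')$. Dividing by $N$ and letting $N\to\infty$ gives
\begin{equation}\label{var}
\int_J\Big(A'(p;\mathcal D\zeta-a\,\mathcal D\eta)+A(p)\eta'\Big)ds\geq0 .
\end{equation}

The functional $(Y,\tau)\mapsto\int_JA'(p;Y)\,ds+\tau$ is sublinear and continuous on $L^2(J;\R^2)\times\R$. By \eqref{var} it is nonnegative on the linear subspace of pairs $(\mathcal D\zeta-a\mathcal D\eta,\int_JA(p)\eta')$. By the Hahn--Banach theorem it dominates a linear functional that vanishes on this subspace. Such a functional has the form $\int_Jz\cdot Y\,ds+\tau$, with $z\in L^2$ and $z(s)\in\partial A(p(s))$ for a.e.\ $s$.

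Put $b:=z_1$ and $k:=z_2-sz_1$, so that $z\cdot\mathcal D\zeta=-b\zeta+k\zeta'$. Taking $\eta=0$ and then $\zeta=0$, we find
\begin{equation}\label{EL}
k'=-b,\qquad\big(A(p)-ak\big)'=ab
\end{equation}
in the sense of distributions on $J$. In particular $k$, like $g$, is bounded on $J$. Since $|z|\leq C(1+|p|)$,
$$
c_1|p|^2-A(0)\leq z\cdot p=bg+ka\leq C(1+|p|).
$$
So $p$ and $z$ are bounded on $J$.

\medskip

2. {\it An identity.} Let $J'\subset J$ be a set of full measure on which $p$ and $z$ obey these bounds, $z\in\partial A(p)$, and the functions $k$ and $A(p)-ak$ agree with their continuous representatives. For $\sigma,\tau\in J'$ a direct computation and \eqref{EL} give
\begin{align*}
z(\sigma)\cdot(p(\tau)-p(\sigma))&=b(\sigma)\int_\sigma^\tau(a-a(\tau))\,ds+k(\sigma)(a(\tau)-a(\sigma)),\\
A(p(\tau))-A(p(\sigma))&=a(\tau)k(\tau)-a(\sigma)k(\sigma)+\int_\sigma^\tau ab\,ds .
\end{align*}
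Subtracting and using $k'=-b$, we obtain
\begin{equation}\label{identity}
A(p(\tau))-A(p(\sigma))-z(\sigma)\cdot(p(\tau)-p(\sigma))=\int_\sigma^\tau(b-b(\sigma))(a-a(\tau))\,ds .
\end{equation}

3. {\it Conclusion.} Let $a_-$ and $a_+$ be the essential infimum and supremum of $a$ on $J$, and suppose that $a_-<a_+$. Given a small $\e>0$, choose $\tau_\pm\in J'$ with $|a(\tau_\pm)-a_\pm|<\e$. Then choose $\sigma\in J'$ between $\tau_-$ and $\tau_+$ as follows. If $\tau_-<\tau_+$, let $b(\sigma)$ be within $\e$ of the essential infimum of $b$ between these two points. If $\tau_+<\tau_-$, use the essential supremum instead.

In both cases the right side of \eqref{identity} is at most $C\e$, for $\tau=\tau_+$ and for $\tau=\tau_-$. Adding the two inequalities and using $z(\sigma)\in\partial A(p(\sigma))$, we get
$$
A(p(\tau_+))+A(p(\tau_-))-2A\Big(\frac{p(\tau_+)+p(\tau_-)}2\Big)\leq C\e .
$$
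The points $p(\tau_\pm)$ stay bounded and are at least $a_+-a_--2\e$ apart. As $\e\to0$ this contradicts the strict convexity of $A$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{ALD} S. Aubry and P. Y. Le Daeron, The discrete Frenkel--Kontorova model and its extensions I, {\it Physica D} 8 (1983), 381--422.

\bibitem{AL} M. Avellaneda and F.-H. Lin, Un th\'eor\`eme de Liouville pour des \'equations elliptiques \`a coefficients p\'eriodiques, {\it C. R. Acad. Sci. Paris S\'er. I} 309 (1989), 245--250.

\bibitem{Ba1} V. Bangert, Mather sets for twist maps and geodesics on tori, {\it Dynamics Reported} 1 (1988), 1--56.

\bibitem{Ba2} V. Bangert, On minimal laminations of the torus, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 6 (1989), 95--138.

\bibitem{Be} S. Bernstein, \"Uber ein geometrisches Theorem und seine Anwendung auf die partiellen Differentialgleichungen vom elliptischen Typus, {\it Math. Z.} 26 (1927), 551--558.

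\bibitem{BD} A. Braides and A. Defranceschi, {\it Homogenization of Multiple Integrals}, Oxford University Press, 1998.

\bibitem{CL} L. A. Caffarelli and R. de la Llave, Planelike minimizers in periodic media, {\it Comm. Pure Appl. Math.} 54 (2001), 1403--1441.

\bibitem{DS} D. De Silva and O. Savin, Minimizers of convex functionals arising in random surfaces, {\it Duke Math. J.} 151 (2010), 487--532.

\bibitem{DT} E. DiBenedetto and N. S. Trudinger, Harnack inequalities for quasi-minima of variational integrals, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 1 (1984), 295--308.

\bibitem{E} W. E, A class of homogenization problems in the calculus of variations, {\it Comm. Pure Appl. Math.} 44 (1991), 733--759.

\bibitem{GG} M. Giaquinta and E. Giusti, On the regularity of the minima of variational integrals, {\it Acta Math.} 148 (1982), 31--46.

\bibitem{Gi} E. Giusti, {\it Direct Methods in the Calculus of Variations}, World Scientific, 2003.

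\bibitem{H} E. Hopf, On S. Bernstein's theorem on surfaces $z(x,y)$ of nonpositive curvature, {\it Proc. Amer. Math. Soc.} 1 (1950), 80--85.

\bibitem{J} H. Junginger-Gestrich, A Morse type uniqueness theorem for non-parametric minimizing hypersurfaces, arXiv:0707.0017.

\bibitem{JV} H. Junginger-Gestrich and E. Valdinoci, Some connections between results and problems of De Giorgi, Moser and Bangert, arXiv:0707.3327.

\bibitem{Mo} J. Moser, Minimal solutions of variational problems on a torus, {\it Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire} 3 (1986), 229--272.

\bibitem{MS} J. Moser and M. Struwe, On a Liouville-type theorem for linear and nonlinear elliptic differential equations on a torus, {\it Bol. Soc. Brasil. Mat.} 23 (1992), 1--20.

\bibitem{Sa} O. Savin, $C^1$ regularity for infinity harmonic functions in two dimensions, {\it Arch. Ration. Mech. Anal.} 176 (2005), 351--361.

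\bibitem{S1} W. Senn, Strikte Konvexit\"at f\"ur Variationsprobleme auf dem $n$-dimensionalen Torus, {\it Manuscripta Math.} 71 (1991), 45--65.

\bibitem{S2} W. Senn, Differentiability properties of the minimal average action, {\it Calc. Var. Partial Differential Equations} 3 (1995), 343--384.

\bibitem{WW} K. Wang and J. Wei, On solutions with polynomial growth to an autonomous nonlinear elliptic problem, arXiv:1212.6469.

\end{thebibliography}

\end{document}
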